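\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title[Viscosity solutions and energy defects]{Viscosity solutions, integrable vorticity and energy defects in 2D flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inviscid limits of planar flows with vorticity in $L^p$, $p>1$, conserve energy. We show that this fails for $p=1$. We construct a finite-energy initial velocity with integrable vorticity for which the unforced Navier--Stokes solutions, along a sequence of vanishing viscosities, concentrate almost all of their energy at one point in finite time. The limit is a renormalized solution of the Euler equations, and it loses that energy. We also construct a finite-energy initial velocity whose vorticity is a finite measure and for which an inviscid limit does not solve the Euler equations. Thus the concentrations of DiPerna and Majda can be created by the flow, and they need not cancel.
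\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This article deals with the fate of kinetic energy in the vanishing viscosity limit of planar flows whose vorticity has finite mass. In the Kraichnan--Batchelor picture of turbulence, enstrophy travels to small scales and energy does not. Lopes Filho, Mazzucato and Nussenzveig Lopes \cite{LMN} showed that flows of finite enstrophy have no viscous enstrophy defect, so that this picture calls for rough data. They used the name \emph{viscosity solution} for a weak Euler solution which is a limit, along a sequence of viscosities, of Navier--Stokes solutions with fixed initial data. They asked which properties set such solutions apart.

Two such properties are now known. Viscosity solutions with vorticity in $L^p$ are renormalized if $p\ge1$, see \cite{CS,CNSS}, and they conserve energy if $p>1$, see \cite{CLNS} and, for the full plane, \cite{CCS}. In particular, the non-conservative solutions with $L^p$ vorticity built by convex integration in \cite{BCK} are not viscosity solutions.

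At the endpoint one meets the vortex sheet problem. DiPerna and Majda \cite{DM87,DM88} observed that bounds on the energy and on the mass of vorticity allow energy to concentrate. Their examples are steady flows, in which the concentration is put in by hand. This left two questions. Can concentration develop from fixed initial data? Is the limit always a weak solution, the property they called concentration-cancellation? The answer to the second question is yes if the singular part of the vorticity has one sign \cite{Del,Maj,VW,Sch}. The first remained open even for integrable vorticity. Lanthaler, Mishra and Par\'es-Pulido \cite{LMP} proved that strong convergence is equivalent to conservation of energy by the limit, and asked whether energy is conserved in Delort's class. It is known that the viscous dissipation of energy tends to zero in that class \cite{DP,ELN}, but this does not exclude concentration.

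We answer both questions for finite-energy flows in the full plane. There is an integrable initial vorticity whose viscosity solution conserves energy up to time $1$ and then loses all but an arbitrarily small part of it to a point (Theorem \ref{A}). There is also a finite measure of finite energy for which concentration-cancellation fails (Theorem \ref{B}). Our vorticities change sign and we do not obtain compact support. Existence of weak solutions for vorticity of arbitrary sign has recently been announced in \cite{Li}; Theorem \ref{B} concerns the viscous approximation and does not bear on existence by other means.

Both results rest on one construction, Theorem \ref{C}. It shows that a Reynolds stress of size $\ve^2$ can be produced in an exact, unforced, smooth flow by adding vorticity of mass $O(\ve)$ at the initial time. The main new device is a single fast dipole which bounces among much weaker point vortices, in an order of our choosing, and so steers them.

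Several ingredients come from elsewhere. Subsolutions are used in the spirit of \cite{DS}, and the idea of averaging a stress along the paths of a small Lamb dipole is from \cite{BCK}. Our confinement lemma follows Meyer \cite{Mey}, who built on \cite{ISG}. We use the classical theory of three vortices \cite{Are}, the methods of Melnikov and Wa\.zewski, and the extremal aiming rule of \cite{KS}. Control of point vortices by one vortex with a \emph{prescribed} path was studied in \cite{DG}; here all vortices move freely.

The rest of the article has six sections. Section 2 contains the statements and some elementary tools. In Section 3 we replace a subsolution by point vortices subject to small controls. In Section 4 a dipole carries out these controls, up to tiny jumps. In Section 5 we remove the jumps and pass to smooth flows. In Section 6 we build the two counterexamples, and Section 7 lists open problems.

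We end by fixing notation. We identify the plane with $\mathbb C$ and write $\partial,\bar\partial$ for the complex derivatives, so that $\dive F=2\re\partial F$ and $\curl F=\dive(-iF)$. We set $k(x)=i/\bar x$, so that $K=k/2\pi$ is the Biot--Savart kernel. A point vortex of \emph{strength} $\Gamma$ has circulation $2\pi\Gamma$. The $L^2$ norm is $\|\cdot\|$, and we call $\|u\|^2$ the energy. Time runs over $[0,T]$ with $T=2$, and estimates are uniform in time. Convergence in $C_wL^2$ means weak convergence in $L^2$, uniformly in time. Finally, $\varphi_h$ is a nonnegative radial mollifier supported in $h/2<|x|<h$.

\section{Viscosity solutions and subsolutions}

In this section we state our results. For a divergence-free $u_0\in L^2$, let $u^\nu$ be the Leray solution of the unforced Navier--Stokes equations with viscosity $\nu$ and data $u_0$. Consider, for divergence-free $u$ and $\omega=\curl u$, the equation
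\begin{equation}\label{ER}
\partial_t\omega+\curl\partial(u^2+R)=0 .
\end{equation}
The complex square $u^2$ encodes the trace-free part of $u\otimes u$. Thus \eqref{ER} with $R=0$, in the sense of distributions, is the usual weak velocity formulation of the Euler equations. For smooth $u$ we have $-i\partial(u^2)=u\omega$.

\begin{theorem}\label{A}
For each $\ve>0$ there are a divergence-free $u_0\in L^2$ with $\curl u_0\in L^1$, a sequence $\nu_n\to0$ and a point $x_*$, such that $u^{\nu_n}\to u$ in $C_wL^2$ and:
\begin{enumerate}
\item[(a)] $u$ is a weak solution of the Euler equations, and its vorticity belongs to $C([0,2];L^1)$ and is a renormalized solution of the vorticity equation;
\item[(b)] for $t<1$ the convergence is strong and $\|u(t)\|=\|u_0\|$;
\item[(c)] for $1\le t\le2$,
\[
|u^{\nu_n}(t)|^2\rightharpoonup|u(t)|^2+\delta_{x_*},\qquad \|u(t)\|^2=\|u_0\|^2-1\le\ve .
\]
\end{enumerate}
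\end{theorem}

\begin{theorem}\label{B}
There are a divergence-free $u_0\in L^2$, whose vorticity is a finite measure, and a sequence $\nu_n\to0$, such that $u^{\nu_n}$ converges in $C_wL^2$ to a field which is not a weak solution of the Euler equations.
\end{theorem}

By a \emph{subsolution} with \emph{stress} $R$ we mean a smooth solution of \eqref{ER} such that $u=K*\omega$ and $\omega$ has compact support and zero mean. If $R=0$ we speak of a \emph{smooth solution}. We will modify a smooth solution in a region from which its vorticity looks small. In the next definition $\alpha_0$ is a small absolute constant.

\begin{definition}
Let $\bar u$ be a smooth solution with vorticity $\bar\omega$. A bounded open set $\cA\subset[0,T]\times\mathbb C$ with nonempty connected time slices is a \emph{clearing} for $\bar u$ if there are finitely many smooth paths $o_j(t)$ and numbers $\rho_j>0$ with $\sum\rho_j<\alpha_0$, such that
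\[
\supp\bar\omega(t)\subset\cO(t)\equiv\bigcup B(o_j(t);\rho_j^4),\qquad \cA(t)\cap\bigcup B(o_j(t);\rho_j^2)=\emptyset .
\]
\end{definition}

On $\bar u$ and $\bar\omega$ the bar is a label, not complex conjugation.

\begin{theorem}\label{C}
There is an absolute constant $C_0\ge1$ with the following property. Let $\cA$ be a clearing for $\bar u$. Let $U=\bar u+w$ be a subsolution with stress $R$, such that $\curl w$ and $R$ have compact support in $\cA$ and $w=0$ on $\cO$. Suppose that, for a constant $E$,
\[
G(t)\equiv E-\|U(t)\|^2>C_0\|R(t)\|_{L^1},\qquad 0\le t\le T.
\]
Then there are smooth solutions $u_\la$, with vorticities $\theta_\la+\mu_\la$, such that as $\la\to\infty$:
\begin{enumerate}
\item[(i)] $\|u_\la\|^2\to E$, and $u_\la\to U$ in $C_wL^2$ and in $C([0,T];L^1_{\rm loc})$; hence $\|u_\la-U\|^2\to G$;
\item[(ii)] $\theta_\la$ is supported in $\cO$ and tends to $\bar\omega$ in $C([0,T];L^1)$;
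\item[(iii)] $\|\mu_\la\|_{L^1}\le\max_t\big(\|\curl w\|_{L^1}+C_0\sqrt G\big)+o(1)$, and the mass of $\mu_\la$ outside a fixed disk tends to zero;
\item[(iv)] for some $\Lambda\to\infty$, $\mu_\la(t)$ is supported in at most $\Lambda$ disks $B(X_j(t);\Lambda^{-8})$, where the $X_j$ are smooth, $|\dot X_j|\le\Lambda$ and $|X_j-X_l|\ge1/\Lambda$.
\end{enumerate}
\end{theorem}

We will use three elementary facts. First, let $f$ be smooth, of zero mean and supported in a disk. Bogovski\u\i's formula gives $F$, supported in the same disk, with $\dive F=f$ and with scale-invariant estimates. Then $\cR f\equiv4i\bar\partial F$ satisfies $\curl\partial\cR f=\Delta f$.

Second, adding $\bar\partial^2\Phi$ to the stress, with $\Phi$ real, does not affect \eqref{ER}. Conversely, if $\curl\partial R=0$ on a disk, then $R=\bar\partial^2\Phi$ there for a real $\Phi$, the Airy function, with scale-invariant estimates. An Airy function also exists outside a disk if $R$ is antiholomorphic and $O(|x|^{-4})$ there: take $\Phi=2\re\Phi_1$, where $\Phi_1''=\bar R$ and $\Phi_1=O(|x|^{-2})$. Cutting $\Phi$ off far away makes such a stress compactly supported, at an arbitrarily small cost in $L^1$.

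Third, we need the steady vortices of \cite{DM87}. For each $\ve>0$ there is a radial $\psi\in C_c^\infty(B(0;1))$ with $\int\psi=0$, $\|\nabla\psi\|=1$ and $\|\Delta\psi\|_{L^1}\le\ve$. To see this, smooth out $M^{-1/2}\min\{M,\log_+(1/2|x|)\}$ with $M$ large, subtract a multiple of a fixed bump, and normalize. With $\psi_\ell=\psi((x-x_0)/\ell)$, we call $b=i\nabla\psi_\ell$ an \emph{eddy} of radius $\ell$. It satisfies $\|b\|=1$, $\|b\|_{L^1}=O(\ell)$, $\|\curl b\|_{L^1}\le\ve$ and $\curl\partial(b^2)=0$. Hence, if $U$ has stress $R$, then
\begin{equation}\label{eddy}
U+a(t)b\quad\text{has stress}\quad R-2aUb-\cR\partial_t(a\psi_\ell).
\end{equation}
The stress changes by $O(\ell)$ in $L^1$ and the energy by $a^2+O(\ell)$. This remains true if $x_0$ moves along a smooth path.

\section{From subsolutions to controlled point vortices}

In Sections 3--5 we prove Theorem \ref{C}, whose data are now fixed. We call a quantity \emph{tame} if it is bounded by a power of $\la$. Every parameter will be a power of $\la$, with an exponent which is large compared with those chosen before it. We write $O_*(X)$ for a quantity bounded by $\la^CX$, where $C$ does not depend on the exponent being chosen or on later ones. Compact subsets of $\cA$ called \emph{fixed} do not depend on $\la$. Since the slices are connected, each point of $\cA$ lies on a smooth path in $\cA$ defined on all of $[0,T]$.

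We first absorb most of the stress and make the energy nearly constant.

\begin{lemma}\label{lamb}
There are smooth $\mu,R',J$, with tame $C^2$ norms and supports in a fixed compact subset of $\cA$, such that $\int\mu=0$ and, with $v=\bar u+K*\mu$,
\begin{gather*}
\partial_t\mu+\dive(v\mu-i\partial R'+J)=0,\\
\|R'\|_{L^1}+\|J\|_{L^1}+\big|\|v\|^2-E\big|+\|K*\mu\|_{L^\infty(\cO)}=O(\la^{-7}).
\end{gather*}
Moreover $\mu(t)\to\curl w(t)$ as distributions, and $\|\mu\|_{L^1}\le\|\curl w\|_{L^1}+C_0\sqrt G+o(1)$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the vorticity of the Lamb dipole with unit velocity along the real axis \cite[\S165]{Lamb}. It is Lipschitz and compactly supported, $W=K*\varpi\in L^2$, and
\[
\dive((W-1)\varpi)=0,\qquad \int\varpi=0,\qquad\int x\varpi=im,\quad m>0 .
\]
Write $\varpi=\dive P$ with $P$ bounded and compactly supported. Fix $0\le\chi\in C_c^\infty(0,1)$ with $m\int\chi^2=1$, and define $A(t)>0$ by $A^2\|\chi\|_{L^\infty}^2\|W\|^2=G/2$. Write $R=\sum_{l=0}^3i^lR_l$ with $R_l=(\re i^{-l}R)_+$. If $C_0$ is large, then $\sum\int R_l\le A^2$.

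Let $h=\la^{-14}$, let $r$ be much smaller, and divide $[0,T]$ into slots of length $\tau\asymp\la^{-7}r$. In the slot which starts at $t_0$, choose $(x_0,l)$ at random with density $R_l(t_0,x_0)/A(t_0)^2$, and with the remaining probability set $a=0$. Different slots are independent. Put
\begin{gather*}
e=\exp(il\pi/4),\qquad a=A(t_0)\chi((t-t_0)/\tau),\qquad \dot X=ae/r,\qquad X(t_0)=x_0,\\
\mu_d=ar^{-2}\varpi(\bar e(x-X)/r),\qquad u_d=K*\mu_d .
\end{gather*}
The dipole travels a distance $O(\la^{-7})$ in each slot. Since $w\bar\omega=0$, the function $\mu_1=\curl w+\mu_d$ satisfies
\begin{gather*}
\partial_t\mu_1+\dive\big((U+u_d)\mu_1-i\partial R+f\big)=0,\\
f=-\dot ar^{-1}eP(\bar e(x-X)/r)-U\mu_d-u_d\curl w .
\end{gather*}
Here $\|f\|_{L^1}=O(\la^7)$. We have $\delta_0-\varphi_h=\Delta g_h$, with $g_h$ radial, supported in $\overline{B(0;h)}$, and $\|\nabla g_h\|_{L^1}\le Ch$. Therefore $f-f*\varphi_h=\partial(4\bar\partial g_h*f)$ is accounted for by a stress of size $O(\la^{-7})$. Up to an error $O(r^{1/2})$ in $L^1$, $f*\varphi_h$ equals
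\[
imre\,\dot a\,\varphi_h(x-X)=\partial_t\big(imre\,a\,\varphi_h(x-X)\big)+i\partial(e^2S)+i\bar\partial S,
\]
where $S=ma^2\varphi_h(x-X)$. The last term is divergence-free.

On each slot let $\tilde R$ be the expectation of the time average of $e^2S$. It is the sum of the functions $i^lR_l(t_0)$, each convolved with a probability density supported within $O(\la^{-7})$ of the origin. Thus $\|R-\tilde R\|_{L^1}=O(\la^{-7})$. The integrals of $e^2S-\tilde R$ over the slots are independent, centered, and $O_*(\tau)$ in $H^4$. By Doob's inequality there is an outcome for which
\[
Q=imre\,a\,\varphi_h(x-X)+i\partial\int_0^t(e^2S-\tilde R)
\]
is $O(r^{1/4})$ in $C^1$. Then $\mu_1+\dive Q$ satisfies the required equation, with the required bounds on $R'$ and $J$, and the energy of the corresponding field $v$ is $\|U\|^2+a^2\|W\|^2+o(1)\le E-G/3$.

So far $\mu$ is Lipschitz and $R',J$ are bounded, with tame norms. Mollify them in space and time at a much smaller scale, after contracting the time interval by a comparable amount. Finally use \eqref{eddy} to add an eddy of still smaller radius and amplitude $(E-\|v\|^2)^{1/2}$, centered on a path in $\cA$. The remaining assertions follow by inspection.
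\end{proof}

We will work with point vortices $z_j$, of strengths $\Gamma_j$, together with a smooth vorticity $\theta$ supported in $\cO$. The system is
\begin{equation}\label{hyb}
\begin{gathered}
\dot z_j=B_j\equiv K*\theta(z_j)+\sum_{l\ne j}\Gamma_lk(z_j-z_l),\\
\partial_t\theta+\Big(K*\theta+\sum\Gamma_lk(\cdot-z_l)\Big)\cdot\nabla\theta=0,\qquad\theta(0)=\bar\omega(0).
\end{gathered}
\end{equation}
It conserves $H(z,\theta)=-\frac1{2\pi}\iint_{x\ne y}\log|x-y|\,d\varsigma\,d\varsigma$, where $\varsigma=\theta+2\pi\sum\Gamma_j\delta_{z_j}$. Let $S_j$ be the $\bar\partial$ derivative, at $z_j$, of the field which defines $B_j$. This is the strain felt by $z_j$.

The field which the vortices induce in $\cO$ will always be harmonic and $O(\la^{-7})$. By the stability of smooth Euler flows, $\theta-\bar\omega$ is then $O(\la^{-7})$ in $C^1$ and $\theta$ stays supported in a fixed compact subset of $\cO$. For two such solutions, with differences denoted by $\Delta$,
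\begin{equation}\label{stab}
\frac d{dt}\|\Delta\theta\|_{L^1}\le C\|\Delta\theta\|_{L^1}+C\|\Delta(\text{induced field})\|_{L^\infty(\cO)} .
\end{equation}

\begin{lemma}\label{cloud}
There are a tame number of paths $y_j$ in a fixed compact subset of $\cA$, strengths $\Gamma_j=O(\la^{-7})$, and weights $\sigma_{jl}(t)=\sigma_{lj}(t)\ge0$ which vanish unless $|y_j-y_l|\le1/\la$, such that:
\begin{enumerate}
\item[(a)] $\|y_j\|_{C^2}$, $|\Gamma_j|^{-1}$ and $|y_j-y_l|^{-1}$ are tame, and $\sum\Gamma_j^2=O(\la^{-7})$;
\item[(b)] the measure $2\pi\sum\Gamma_j\delta_{y_j}$ tends to $\curl w$ and has mass at most $\max_t\|\mu\|_{L^1}+o(1)$; its integral, and its field in $\cO$, are $O(\la^{-7})$;
\item[(c)] at $(y,\bar\omega)$ we have $H=E+O(\la^{-7})$, $|S_j|\ge1$, and
\[
\sum_{j,l}\sigma_{jl}+\sum_j\Big|\Gamma_j(\dot y_j-B_j)-\sum_l\sigma_{jl}k(y_j-y_l)\Big|=O(\la^{-7}).
\]
\end{enumerate}
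\end{lemma}

\begin{proof}
\emph{Densities.} Choose a smooth tame $P\ge2|R'|$, supported in a fixed compact subset of $\cA$, with $\|P\|_{L^1}=O(\la^{-7})$. Put $F=v\mu-i(\partial R'+\bar\partial P)+J$, so that $\partial_t\mu+\dive F=0$. By a \emph{bump} we mean a smooth probability density, translated along a smooth path, whose support stays in $\cA$. Fix a bump $\phi_1$ and a compact set $\mathcal K_1\subset\cA$ which contains the supports of $\mu,F,\phi_1$. By connectedness of the slices and a partition of unity in time, there is a compact $\mathcal K_2\subset\cA$, containing $\mathcal K_1$, with this property: every bounded function supported in $\mathcal K_1$, of zero spatial mean, is the divergence of a field supported in $\mathcal K_2$, with a comparable bound. Let $\phi$ be an average of bumps which is positive on $\mathcal K_2$, and put
\[
\rho=\tfrac12(\mu^2+\la^{-14}\phi^2)^{1/2}+c(t)\phi_1,\qquad\rho_\pm=\rho\pm\mu/2,
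\]
where $c\ge0$ is the least function for which $\int\rho$ is constant. The function $\partial_t(\rho-\la^{-7}\phi/2)$ is supported in $\mathcal K_1$ and has zero mean. Hence $\partial_t\rho_\pm+\dive F_\pm=0$, with $F_+-F_-=F$ and $|F_\pm|=O_*(\rho_\pm)$.

By the superposition principle \cite[Theorem 8.2.1]{AGS}, $\rho_\pm$ are the time marginals of measures on paths with velocities $F_\pm/\rho_\pm$. Give each path an independent random translation at a very small scale, and mollify it in time at a much smaller scale. We obtain a signed measure on paths, of total mass $M=2\int\rho$. Its paths have tame $C^2$ norms, its densities and flux have tame $C^1$ norms, and its signed density and flux differ from $\mu$ and $F$ by an arbitrarily high power of $1/\la$.

\emph{Sampling.} Draw $N$ independent paths $y_j$ from this measure, with strengths $\pm M/2\pi N$ according to their sign. Let $\phi'$ be an average of bumps which is positive on a neighborhood of $\supp\phi$. Draw $N$ further paths $y_l'$ with density $\phi'$, each moving with its bump, and give them strength $\la^{-7}/N$. These contribute $O(\la^{-7})$ to the mean velocity, to the mean energy, and to $\sum|\Gamma_j(\dot y_j-B_j)|$.

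Let $f_j=\Gamma_j(\dot y_j-v(y_j))$ and let $L$ be a tame bound for $|f_j/\Gamma_j|$. For a very small $\ell$, chosen before $N$, the weight of a pair $(y_j,y_l')$ and the weight of a pair $(y'_l,y'_{l'})$ are respectively
\[
\frac{2\varphi_\ell(h)}{N\phi'(y_l')}\big(\ell L|\Gamma_j|+(ih)\cdot f_j\big),\qquad
\frac{\varphi_\ell(h)}{\pi N^2\phi'(y'_l)\phi'(y'_{l'})}\Big(P+2\re\big(\bar R'h/\bar h\big)\Big).
\]
Here $h$ is the first point minus the second, and $P,R'$ are evaluated at the midpoint. All weights are nonnegative, and the expectation of their sum is $O(\la^{-7})$. Replace the sums $\sum\sigma k$ by their means, conditional on the path on which they act, and expand in $\ell$. The first weights give $f_j$ at $y_j$, and they give $-(F-v\mu)/(2\pi N\phi')$ at $y_l'$. The second give $-i(\partial R'+\bar\partial P)/(2\pi N\phi')$ at $y_l'$. The errors add up to $O_*(\ell)$, apart from the negligible one made in the previous paragraph. What is left on the paths $y_l'$ has total size $\|J\|_{L^1}/2\pi$.

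To control fluctuations we use
\begin{equation}\label{sup}
\mathbb E\sup_t|Y|^2\le\mathbb E|Y(0)|^2+2\int_0^T\mathbb E|Y||\dot Y|\,dt .
\end{equation}
If $Y$ is a centered average over the sample of a function with tame Lipschitz norm, then \eqref{sup} is $O_*(N^{-1/2})$. This applies to the sums above, to any finite set of test functions, and to the velocity and energy kernels cut off at a small scale $\epsilon$.

For the singular parts, let $Q_s$ be $N^{-2}$ times a smooth count of the pairs at distance at most $s$. Then $\mathbb EQ_s^2=O_*(s^4+N^{-2}s^2)$ and $|\dot Q_s|=O_*(Q_{2s}/s)$. So \eqref{sup} gives $\mathbb E\sup Q_s/s=O_*(s^{1/2}+N^{-1}s^{-1/2})$. The sum over dyadic $s\in[N^{-3/2},\epsilon]$ is $O_*(\epsilon^{1/2}+N^{-1/4})$. Two given paths come within distance $s$ with probability $O_*(s)$. We delete the paths which come within $N^{-3/2}$ of another; their expected number is $O_*(N^{1/2})$. Choose $\epsilon$, then $N$, and apply Markov's inequality. We obtain a sample with all the stated properties except $|S_j|\ge1$.

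\emph{Strain.} Replace each vortex by two of strength $\Gamma_j/2$ at $y_j\pm s\exp(i\Gamma_jt/4s^2)$, with $s$ very small, and divide each weight equally among the four new pairs. The two halves rotate at their natural speed, so the equation in (c) acquires an error $O_*(s)$. The energy changes by $O(N^{-1}\log\la)+O_*(s)$, and the strain is now at least $|\Gamma_j|/8s^2-O_*(1)$.
\end{proof}

We call these vortices the \emph{cloud}. We add an even number $n_0\ge4$ of \emph{anchors}, at the points $\la^4\exp(2\pi il/n_0)$, with strengths $(-1)^l\la^{-3}$. One strength is altered by $O(\la^{-7})$ to make the total circulation zero. Seen from $\cA(t)$, the disks $B(o_j;\rho_j^3)$ subtend a total angle at most $C\alpha_0$. We may therefore fix $n_0$ so that, from each point of $\cA(t)$, more than three quarters of the anchors are reached by segments which miss these disks.

Set $\gamma=1/\la$. For a pair $(a,b)$ of vortices define the velocity vector $W^{ab}$ by
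\[
W^{ab}_a=\frac{\gamma^2}{\Gamma_a}k(z_a-z_b),\qquad W^{ab}_b=\frac{\gamma^2}{\Gamma_b}k(z_b-z_a),\qquad W^{ab}_j=0\ \text{ otherwise}.
\]
A state is \emph{close} at time $t$ if the cloud is within $\epsilon_0$ of $y(t)$, the anchors are within $1$ of their initial positions, and $\theta$ is as described before \eqref{stab}. A pair is \emph{free} if the segment joining it misses the disks $B(o_j;\frac34\rho_j^3)$ and stays at distance $a_0$ from all other vortices.

\begin{lemma}\label{steer}
The parameters $\epsilon_0,a_0$ can be chosen so that in every close state $H=E+o(\gamma^2)$, all $|S_j|^{-1}$ are tame, and the graph of free pairs is connected. Moreover, for every unit vector $\xi$ in the coordinates of the cloud there is a free pair with
\[
\xi\cdot(B+W^{ab}-\dot y)\le-\epsilon_0/2 .
\]
\end{lemma}

\begin{proof}
The anchors contribute $O(\la^{-3}\log\la)$ to $H$ and $O(\la^{-7})$ to the velocity in bounded sets. The strain at an anchor has modulus $\la^{-11}|n_0^2-10|/24+O(\la^{-12})$, by summation over the polygon. This proves the first two assertions.

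Consider the forces $\Gamma_j(\dot y_j-B_j-\epsilon_0\xi_j)$ on the cloud. By Lemma \ref{cloud}, the weights $\sigma_{jl}$ produce them up to errors of total size $O(\la^{-7})$. The vectors $k(z_j-z_a)$, for the anchors $a$ visible from $z_j$, have length about $\la^{-4}$ and span the plane positively. So the errors are produced by further nonnegative weights, of total size $O(\la^{-3})=o(\gamma^2)$. We give the unused part of $\gamma^2$ to two adjacent anchors. Hence $\dot y-B-\epsilon_0\xi$ is a convex combination of vectors $W^{ab}$ whose segments miss the disks $B(o_j;\rho_j^3)$. One of these pairs satisfies the inequality, with $-\epsilon_0$ on the right. Pairs whose segments miss these disks also form a connected graph.

Suppose that a vortex $z_c$ lies within $a_0$ of such a segment, dividing it in the ratio $s:1-s$. Then $W^{ab}=sW^{ac}+(1-s)W^{cb}+O_*(a_0)$. Both new segments are shorter, by an amount with tame inverse, and lie within $a_0$ of the old one. Repeated subdivision thus ends after a tame number of steps. Keeping both pieces proves connectedness. Keeping the better piece proves the inequality.
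\end{proof}

\section{A dipole as a controller}

We now show that two more vortices can play the part of the controls $W^{ab}$. By a \emph{$\delta$-orbit} we mean a piecewise solution of \eqref{hyb} in which $\theta$ is continuous and the jumps of the vortices have total size at most $\delta$.

\begin{proposition}\label{demon}
Add two vortices of strengths $\pm\gamma$. There is a parameter $d$ such that, for every parameter $\delta$ and large $\la$, the enlarged system has a $\delta$-orbit on $[0,T]$ with the following properties. The old vortices and $\theta$ are always in a close state. The new vortices stay at distance $d(1+o(1))$ from each other and outside the disks $B(o_j;\rho_j^3/2)$. All positions and inverse distances are tame, with exponents independent of $\delta$.
\end{proposition}

Let the new vortices be at $q\pm p/2$. Left alone, they move with velocity $-i\gamma/\bar p$. At each time one old vortex $z_j$ is their \emph{partner}, and the others are at distance at least $a_0/4$. Set
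\[
\kappa=\Gamma_j/\gamma=o(1),\qquad \zeta=\xi+i\eta=\frac{z_j-q}p,\qquad ds=\frac{\gamma\,dt}{|p|^2},\qquad A=\frac1{\bar\zeta^2-1/4}.
\]
With a prime for $d/ds$, a direct computation gives
\begin{equation}\label{shape}
\zeta'=i\big(1+(1+2\kappa\xi)A\big)+P,\qquad(\log p)'=-i\kappa A+O_*(d^2).
\end{equation}
The term $P$ is due to $\theta$ and the other vortices. It is always $O_*(d)$, and for bounded $\zeta$
\begin{equation}\label{pert}
P=-2i\sigma\eta+O_*(d^3),\qquad\sigma=S_j\bar p^{\,2}/\gamma .
\end{equation}
Let $\tilde z$ be $z$ with the position of the partner replaced by $z_j+\gamma p/\Gamma_j$. The interactions of the dipole with its partner cancel in $\tilde z$, so
\begin{equation}\label{imp}
\dot{\tilde z}=B(z,\theta)+O_*(d),
\end{equation}
where $B$ refers to the old vortices only. In all orbits below, $\zeta$ stays away from $\pm1/2$. The conserved energy is then $H(z,\theta)+4\pi\gamma^2\log|p|+o(\gamma^2)$. By Lemma \ref{steer}, if $|p|=d$ initially then $|p|=d(1+o(1))$ as long as the state is close. This justifies the estimates above, by continuity in time.

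For $P=0$, equation \eqref{shape} reads $\zeta'=i(1+2\kappa\xi)\nabla h$, where
\[
h=\log\Big|\frac{\zeta-1/2}{\zeta+1/2}\Big|+\frac{\log(1+2\kappa\xi)}{2\kappa}=\xi\,g(\zeta).
\]
The function $g$ is smooth, also in $\kappa$, and $g(i\eta)=f(\eta)\equiv1-(\eta^2+\frac14)^{-1}$. The imaginary axis is invariant and carries two saddles, $\pm i\sqrt3/2$. For $\kappa=0$ the set $g=0$ is the oval $\eta^2=\xi\coth\xi-\xi^2-\frac14$. Its right half is an orbit from the lower saddle to the upper one.

Near the saddles we use $(\xi,g)$ as coordinates. For a small absolute constant $\beta$, let $Q_\mp$ be the boxes $|\xi|,|g|\le\beta$ around the lower and upper saddles. Put $(X,Y)=(\xi,g)$ in $Q_-$ and $(X,Y)=(g,\xi)$ in $Q_+$. Then
\begin{equation}\label{box}
X'=mX+O_*(d^2),\qquad Y'=-mY+O_*(d^2),
\end{equation}
where $m=m(X,Y)=\sqrt3+O(\beta)$. Orbits leave a box only through $X=\pm\beta$, and they do so transversally. Let $s_*=\la/\min|\kappa|$, the minimum being over all partners. A state is \emph{docked} in a box if its orbit remains there for $0\le s\le s_*+1$. In that case $|X|\le\beta/2$ for $s\le s_*$.

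\begin{lemma}\label{release}
In a docked state, move the partner so that $X$ increases by $\alpha\in[0,\delta d^3]$ and $Y$ is unchanged. There is an interval of values of $\alpha$ on which the orbit leaves through $X=\beta$ at a time in $[s_*/10,s_*/2]$. On this interval the value of $\arg p$ at the exit is continuous and varies by more than $10\pi$.
\end{lemma}

\begin{proof}
Let $Z$ consist of $\log p$, $q$, the other vortices and $\theta$, the last measured in $L^1$. The remainders in \eqref{box} have Lipschitz constants $O_*(d^2)$ in $(X,Y,Z)$. For the difference of two orbits in the box, \eqref{shape} and \eqref{stab} give $|\Delta Z|'\le C(|\Delta X|+|\Delta Y|)+O_*(d)|\Delta Z|$. Hence, in the cone $\Delta X\ge\max(|\Delta Y|,d|\Delta Z|)$, we have $\Delta X'\ge\Delta X$, while $|\Delta Y|'$ and $d|\Delta Z|'$ are at most $\Delta X/2$. The cone is therefore invariant, and $\Delta X\ge\alpha e^s$.

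So no orbit leaves through $X=-\beta$ before time $s_*$. The exit time, truncated at $s_*$, is continuous in $\alpha$. It equals $s_*$ for $\alpha=0$ and is $O(\log\la)$ for $\alpha=\delta d^3$. Take an interval on which it runs from $s_*/10$ to $s_*/2$. Since $(\arg p)'/\kappa\in[\frac12,2]$ in the box, the exit angle varies by at least $|\kappa|s_*/20\ge\la/20$.
\end{proof}

\begin{lemma}\label{hop}
Suppose that the state is docked in $Q_+$ with partner $a$, and that $(a,b)$ was free at most $2d^{1/2}$ earlier. Then two jumps of size at most $\delta d^3$ lead to a state docked in $Q_+$ with partner $b$. This takes a time $\Delta t\asymp|z_a-z_b|d/\gamma$, and
\begin{equation}\label{incr}
\Delta\tilde z=\Delta t\,\big(B+W^{ab}+O_*(d^{1/4})\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $c\ll\beta$. In the region $|\xi|\le c|\eta|$, $|\eta|\ge\frac12$, equation \eqref{shape} gives $\eta'=f(\eta)+O(c^2)$ and $\xi'=-f_\eta(\eta)\xi+O(c^2)$. Since $(\eta f)_\eta\ge1$ there, orbits cross the sides $|\xi|=c|\eta|$ transversally, inward if $\eta>0$ and outward if $\eta<0$. The edge $\eta=-\frac12$ is crossed inward.

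\emph{Flight.} Apply Lemma \ref{release}. The orbits leave $Q_+$ with $\xi=O_*(d^2)$ and climb the upper cone. By the time $\eta=d^{-1/2}$, $\arg p$ has changed by only $o(1)$. We may thus pass to a subinterval on which the heading of the dipole at that moment runs over the directions within $d^{1/4}$ of $z_b-z_a$.

We have $|d\log p/dt|=O_*(\mathrm{dist}^{-2})$, where dist is the distance to the nearest old vortex, and the speed is about $\gamma/d$. So, until the dipole is within $d^{1/2}$ of $z_b$, it moves nearly in a straight line and $\log p$ changes by $O_*(d^{1/2})$. The old vortices move by $O_*(d)$. At the midpoint we declare $b$ to be the partner, and then $\zeta$ is in the lower cone.

The two extreme orbits leave that cone through opposite sides, at a distance $\asymp d^{1/4}|z_a-z_b|$ from $z_b$. The sets of $\alpha$ for which the orbit leaves through a given side, within a time $t=d^{1/2}$, are open and disjoint. Hence some orbit does not leave. Along it, $\eta'=f(\eta)+O(c^2)$ brings $\zeta$ from $|\zeta|\asymp d^{-1/2}$ into $Q_-$ in a time $s=O(d^{-1/2})$, and keeps it there. We have reached a state docked in $Q_-$.

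\emph{Passage to $Q_+$.} Apply Lemma \ref{release} again. At $s=s_*/20$ both $X$ and $Y$ are $O_*(d^2)$, so $h=O_*(d^4)$. The orbits leave $Q_-$ with $g=O_*(d^2)$, follow the right half of the oval for a bounded time, and enter $Q_+$ through $\xi=\beta$. On this arc $\sigma$ is constant up to a factor $1+o(1)$. Also $|\sigma|$ is constant up to such a factor throughout, and $d^2/|\sigma|$ is tame.

We have $h'=\nabla h\cdot P$. In the boxes $|\nabla h|\le C(|X|+|Y|)$, so by \eqref{box} a stay of length at most $s_*+1$ changes $h$ by $O(\beta|\sigma|)$. Along the arc, by \eqref{pert}, the change is the flux of the field $-2i\sigma\eta$ through the half oval, up to $O(\beta|\sigma|)$. This field has divergence $-2\re\sigma$, and no net flux through the axis of the oval. Consequently
\[
\xi g=h=-2\,(\text{area of the half oval})\re\sigma+O(\beta|\sigma|)
\]
during the first $s_*+1$ units of time in $Q_+$.

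As $\alpha$ varies, $S_b$ is constant up to a factor $1+o(1)$, while $\arg p$ makes several turns. So there is one value of $\alpha$ for which $\sigma$ is positive on the arc, and one for which it is negative. For these two orbits $g$ keeps opposite strict signs in $Q_+$. The sets of $\alpha$ for which the orbit leaves in time less than $s_*+1$ through $g=\beta$, or through $g=-\beta$, are open and disjoint, and neither is the whole interval. Some $\alpha$ lies in neither, and it gives a state docked in $Q_+$.

\emph{Impulse.} The time spent within $d^{1/2}$ of the partners is $O_*(d^{3/2})$. Thus $\Delta t$ equals $|z_a-z_b||p|/\gamma$ up to a factor $1+O_*(d^{1/4})$. When the partner changes, $\tilde z_b$ gains $\gamma p/\Gamma_b$ and $\tilde z_a$ loses $\gamma p/\Gamma_a$. At that moment $\gamma p=\gamma^2k(z_b-z_a)\Delta t\,(1+O_*(d^{1/4}))$. Together with \eqref{imp}, this proves \eqref{incr}.
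\end{proof}

\begin{proof}[Proof of Proposition \ref{demon}]
Start with the cloud at $y(0)$ and $|p|=d$. Choose $q$ so that the state is docked in $Q_+$; this is possible by connectedness of the segment $Y=0$. We proceed in rounds. At the start of a round let $\mathsf e=\tilde z-y$, in the coordinates of the cloud, and take the pair $(a,b)$ which Lemma \ref{steer} assigns to the direction of $\mathsf e$. The dipole hops to $a$ along free pairs, which takes a time $O_*(d)$. It then hops between $a$ and $b$ until a time $\Delta t\in[d^{1/2},2d^{1/2}]$ has elapsed.

By \eqref{incr}, $|\mathsf e|^2$ increases by at most $-\frac12\epsilon_0|\mathsf e|\Delta t+O_*(\Delta t^2)$. Hence $\mathsf e=O_*(d^{1/2})$ at all times. For an anchor, $B+W^{ab}=O(\la^{-3})$. So the state remains close, as it does along the trial orbits used above, which last a time $O(d^{1/2})$. There are $O_*(1/d)$ jumps, so their total size is less than $\delta$ and their effect on the energy is negligible.
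\end{proof}

\section{From point vortices to smooth flows}

In this section we complete the proof of Theorem \ref{C}. The vortices will be replaced by blobs whose radius is a power of $\la$, so that their self-energy is small. Errors of that size are amplified exponentially, and we will correct them with weak dipoles sent in from far away.

Consider the smooth Euler flow with initial vorticity $\bar\omega(0)+2\pi\sum\Gamma_j\mu_j(0)$. Each $\mu_j(0)$ is a fixed smooth, radially nonincreasing probability density, rescaled to a disk of radius $r$. Let $\theta(t)$ and $\mu_j(t)$ be the transported pieces, and let $X_j(t)$ be the center of mass of $\mu_j$.

\begin{lemma}\label{conf}
Let $L\ge\la$ bound the number of blobs and all $|\Gamma_j|^{\pm1}$. Suppose that $r\le L^{-C}$, for a large absolute constant $C$. As long as the $X_j$ stay at distance $1/L$ from each other and from $\cO$, and the field of the blobs in $\cO$ is $O(\la^{-7})$, we have $\supp\mu_j\subset B(X_j;e^{10}r^{1/5})$. Moreover $(X,\theta)$ solves \eqref{hyb} up to errors $O_*(r^2)$ in the velocities.
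\end{lemma}

\begin{proof}
Here $O_*$ hides absolute powers of $L$. Put $\rho=r^{1/5}$, and work up to the first time at which the support bound fails. Let $I$ be the supremum, over $j$ and this time interval, of $\int|x-X_j|^2d\mu_j$. By Taylor's formula, the errors in \eqref{hyb} are $O_*(I)$, so $H(X,\theta)$ varies by $O_*(I)$. The conserved energy of the flow is $H(X,\theta)+2\pi\sum\Gamma_j^2\mathcal E_j+O_*(I)$, where $\mathcal E_j=-\iint\log|x-y|\,d\mu_jd\mu_j$.

By the Riesz rearrangement inequality, $\mu_j\otimes\mu_j\{|x-y|<s\}$ is largest at $t=0$, for every $s$. At $t=0$ it equals $1$ for $s\ge2r$. Integrating against $ds/s$, we obtain
\[
\mathcal E_j(0)-\mathcal E_j(t)\ge(\log2)\,\mu_j\otimes\mu_j\{|x-y|\ge4r\}.
\]
The left sides are thus nonnegative, and hence each is $O_*(I)$. Therefore $I\le8r^2+O_*(\rho^2I)$, which gives $I\le9r^2$.

Fix a blob, drop its index and put $z=x-X$. The field of everything else, minus its value at $X$, is $i\Gamma\nabla\psi$, with $\psi$ harmonic and $\psi=O_*(|z|^2)$. Also $\partial_t\psi=O_*(|z|^2)$ at fixed $z$. Indeed, the self-induced motion of another blob changes the integral of a smooth function at a rate $O_*(1)$, by antisymmetry of $k$. Let
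\[
\Phi=\log(|z|/\rho)+\psi/\Gamma-t/T,
\]
and let $\mu^s$ be the restriction of $\mu$ to $|z|>s$. For $s\ge\rho$ and $|z|\ge2s$ we have $k*(\mu-\mu^s)=k(z)+O(I/\rho^3)$. The field $i\Gamma\nabla\Phi=\Gamma k(z)+i\Gamma\nabla\psi$ does not change $\Phi$. So along a particle path with $|z|\ge2s$,
\begin{equation}\label{Phi}
\dot\Phi\le-1/2T+\Gamma\nabla\Phi\cdot k*\mu^s .
\end{equation}
Take $\Theta$ smooth and nondecreasing, equal to $0$ below $1$ and to $1$ above $2$. Use \eqref{Phi} with $s=\rho$ and symmetrize:
\[
\frac d{dt}\int\Theta(\Phi)\,d\mu\le C|\Gamma|\rho^{-2}\|\mu^\rho\|_{L^1}^2=O_*(r^4\rho^{-6}).
\]
Hence, for $s=e^4\rho$, the mass of $\mu^s$ is $O_*(r^4\rho^{-6})$. Its density is $O(r^{-2})$, so $k*\mu^s=O_*(r\rho^{-3})$. Now \eqref{Phi} gives $\dot\Phi<0$ wherever $\Phi\ge5$. Thus $|z|\le e^7\rho$ on the support, and the bound never fails.
\end{proof}

Consider next a dipole with strengths $\pm\gamma'$ at $q\pm p/2$, in an irrotational field $w$. Put $c=-i\gamma'/\bar p$. In the limit of small $p$ it obeys
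\begin{equation}\label{test}
\dot q=c+w(q),\qquad\dot c=\overline{\bar\partial w(q)}\;c^2/\bar c .
\end{equation}

\begin{lemma}\label{scat}
For $w=k$, system \eqref{test} has a solution with $|q|\ge(1+|t|)/C$ and with $q=c_\pm t+O(1)$, $c=c_\pm+O(1/|t|)$ as $t\to\pm\infty$. Here $|c_\pm|=1$ and $c_+=e^{i\alpha}c_-$, with $0<\alpha<\pi/4$.
\end{lemma}

\begin{proof}
With $\zeta=q/c$, the system becomes $\dot\zeta=1-2\im\zeta/|c\zeta|^2$ and $d\log c/dt=i/(|c|^2\zeta^2)$. Take $\zeta(0)=-ib$, with $b$ large, and $c(0)=1$. Then $\zeta=x-ib$ with $\dot x\ge1$, and $|c|=1+O(1/b)$ is a decreasing function of $|x|$. The total deflection is
\[
\alpha=\int_{\mathbb R}\frac{x^2-b^2}{|\zeta|^4}\,\frac{dx}{|c|^2+2b/|\zeta|^2}=O(1/b).
\]
The first factor has integral zero and changes sign at $|x|=b$. The second increases strictly with $|x|$. So $\alpha>0$. A rescaling makes $|c_\pm|=1$.
\end{proof}

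\begin{proof}[Proof of Theorem \ref{C}]
Let $(z,\theta^0)$ be the $\delta$-orbit of Proposition \ref{demon}; now $z$ includes the two new vortices. Divide $[0,T]$ into slots $[t_n,t_{n+1}]$ of a small length $\tau_0$. Then choose, in this order, a large speed $V$, the tolerance $\delta$ and the radius $r$. To each slot and each vortex $z_j$ we assign four weak dipoles, called \emph{probes}, with \emph{target} $z_j$. Each probe has an arrival time $t_*$ in the middle third of its slot, and distinct arrival times are separated by an amount with tame inverse.

\emph{Reference paths.} Rescale the solution of Lemma \ref{scat} to speed $V$ and strength $\Gamma_j$, reflecting it if $\Gamma_j<0$. Rotate it so that the four incoming directions are $i^me$, $m=0,\dots,3$, with $|\arg e|\le\alpha/4$. We choose $e$ so that the eight incoming and outgoing rays from the target miss the disks $B(o_l;2\rho_l^4)$, and make angles with tame inverse with the directions to the other vortices. This is possible if $\alpha_0$ is small, since those disks subtend an angle at most $C\alpha_0$ and the motion during the slot is negligible if $\tau_0$ is small.

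Solve \eqref{test} forward and backward from $t_*$, in the field $w$ of $(z,\theta^0)$, with the data of this model solution centered at $z_j(t_*)$. Put $\tau=|t-t_*|+|\Gamma_j|/V^2$. Consider a path on which $|c|\asymp V$ and $|q-z_j|\ge V\tau/C$, and on which $1+V\tau$ is at most a tame multiple of the distance to $\cO$ and to the other vortices. On it, $|\nabla w|\le C/\tau$ and $|\nabla^2w|\le C/V\tau^2$. So for a nearby approximate solution, $\mathcal N=|\Delta c|+|\Delta q|/\tau$ satisfies
\begin{equation}\label{N}
|\dot{\mathcal N}|\le C\mathcal N/\tau+\text{errors},
\end{equation}
with $C$ absolute. Errors are therefore amplified at most by a fixed power of the ratio of the extreme values of $\tau$.

Let $\epsilon>0$ be a small absolute constant. For $\tau\le V^{\epsilon-2}$, compare $q-z_j(t)$ with the model. The errors are $O_*(1/\tau)$, so $\mathcal N=O_*(V^{C\epsilon})\le V^{1/2}$. For larger $\tau$ we have $|w|=O_*(V^{1-\epsilon})$, and $|\nabla w|=O_*((V\tau)^{-2})$ has integral $O_*(V^{-\epsilon})$. By continuity, for these times,
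\[
c=c_\pm(1+O_*(V^{-\epsilon})),\qquad q-z_j(t_*)=c_\pm(t-t_*)(1+O_*(V^{-\epsilon})),
\]
where now $|c_\pm|=V$. So the conditions for \eqref{N} hold throughout.

Distinct reference paths stay at distance at least $1$ from each other. Indeed, two incoming or two outgoing probes are at very different distances from the origin. An incoming and an outgoing probe are seen from the targets in directions which differ by at least $\alpha/2$.

\emph{Strengths.} The impulse of a probe is $\gamma'p=i\gamma'^2/\bar c$. Its passage will displace the target by $-\Delta(\gamma'p)/\Gamma_j$. For the four probes these displacements are $\gamma_m'^2\,b\,e_m$, where $b=2\sin(\alpha/2)/V|\Gamma_j|$ and $e_m=i^me_0$ are unit vectors. Let $\delta_1=4\delta$. Given $a\in\mathbb C$ with $|a|\le\delta_1$, take $\gamma_m'^2b=\delta_1+\frac12a\cdot e_m$. Then the four displacements add up to $a$, each is $O(\delta_1)$, and $|p|=O_*(\delta^{1/2})$.

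For each family $a=(a_{n,j})$ of such parameters, place blobs of radius $r$ at the points $z_j(0)$ and at the two vortices of each probe, with $(q,c)$ equal to their reference values at $t=0$. Solve the Euler equations and set $\mathsf e_j=X_j-z_j$. Let $\Pi$ be the radial projection onto the disk of radius $\delta_1$. The map $a\mapsto(-\Pi\,\mathsf e_j(t_n))$ is continuous. By Brouwer's theorem it has a fixed point, which we use from now on.

\emph{Tracking.} We claim that $|\mathsf e_j(t_n)|\le\delta_1$ for all $n,j$, and that $|\mathsf e_j|\le C\delta_1$ in between. Argue by continuity in time, assuming also that the probes have $\mathcal N\le\delta^{1/4}$. Lemma \ref{conf} applies. By \eqref{stab}, $\|\theta-\theta^0\|_{L^1}=O_*(\delta)$, with an exponent independent of $\tau_0$ and $V$. The errors in \eqref{N}, including the influence of the probes on each other, are at most $V^C\delta^{1/2}$. This improves the bound on $\mathcal N$.

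The mutual terms cancel in the derivative of $\Gamma_jX_j+\gamma'p$. The interactions of a probe with everything except its target integrate to $O_*(\delta/V)$. Hence, over a slot,
\[
\mathsf e_j(t_{n+1})=\mathsf e_j(t_n)+a_{n,j}+\int_{t_n}^{t_{n+1}}\big(B_j(X,\theta)-B_j(z,\theta^0)\big)dt+O_*(\delta V^{-\epsilon})-\text{jumps}.
\]
The integral is at most $\delta$ by the choice of $\tau_0$, and so are the last two terms. The same computation gives $|\mathsf e_j|\le C\delta_1$ within the slot. By induction $a_{n,j}=-\mathsf e_j(t_n)$, and the claim follows.

\emph{Conclusion.} Let $\theta_\la=\theta$, and let $\mu_\la$ be the sum of all the blobs. The anchors, the dipole of Section 4 and the probes have total mass $o(1)$. Statements (ii)--(iv) follow from Lemmas \ref{lamb}, \ref{cloud} and \ref{conf}. The total circulation is zero and, at $t=0$, the energy is
\[
E+o(1)+O\Big(\log\la\sum\Gamma_j^2\Big)=E+o(1),
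\]
since $r$ and all distances lie between powers of $\la$. The vorticities are bounded in $L^1$ and converge to $\curl U$ as distributions, uniformly in time. Together with the energy bound, this gives (i).
\end{proof}

\section{The counterexamples}

We now iterate Theorem \ref{C}. The following lemma is what allows us to keep the initial data fixed as the viscosity vanishes.

\begin{lemma}\label{NS}
Suppose that smooth solutions $u_n$ are constructed inductively so that $\sum\|u_{n+1}(0)-u_n(0)\|$ stays below a fixed bound. Suppose that, once $u_n$ is fixed, $u_{n+1}(0)-u_n(0)$ can be taken in any prescribed weak neighborhood of zero. Then the choices can be made so that, for $u_0=\lim u_n(0)$ and some $\nu_n\to0$, we have $u^{\nu_n}-u_n\to0$ in $C([0,T];L^2)$.
\end{lemma}

\begin{proof}
Once $u_n$ is fixed, choose $\nu_n<1/n$ so that the Navier--Stokes solution $v$ with data $u_n(0)$ satisfies $\langle v,u_n\rangle>\|u_n\|^2-1/n$ on $[0,T]$. This is the inviscid limit for smooth flows. At fixed viscosity the Leray solution depends continuously, in $C_wL^2$, on data in a bounded subset of $L^2$ with the weak topology, by compactness and uniqueness. So if the later increments are weakly small enough, then $\langle u^{\nu_n},u_n\rangle>\|u_n\|^2-2/n$. The energy inequality gives $\|u^{\nu_n}-u_n\|^2\le\|u_0\|^2-\|u_n\|^2+4/n\to0$.
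\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We pass one unit of energy along a sequence of eddies $b_n$. Let $\ve_n=2^{-n}\ve_0$, with $\ve_0$ small, and $t_n=1-2^{-n}$. Let $\vartheta_n(t)$ be smooth and monotone, equal to $0$ for $t\le t_n$ and to $\pi/2$ for $t\ge t_{n+1}$. Put $c_n=\cos\vartheta_n-1$.

At step $n\ge1$ we construct a smooth solution $u_n$, an eddy $b_n$ and a clearing $\cA_n$ for $u_n$ which contains a cylinder $[0,T]\times D$. We also construct a subsolution $V_n=u_n+w_n$ with stress $R_n$, which satisfies the support conditions of Theorem \ref{C}. We require that $w_n=0$ for $t\le t_n$ and
\begin{equation}\label{ind}
\begin{gathered}
\|R_n\|_{L^1}+\big|\|V_n\|^2-\|u_n\|^2+\sin^2\vartheta_n\big|\le\ve_n^2,\\
\|\curl w_n\|_{L^1}+\|w_n-c_nb_n\|\le2\ve_n .
\end{gathered}
\end{equation}
Before the first step, the smooth solution and $V_0$ are zero, $\cA_0$ is a cylinder and $\vartheta_0\equiv\pi/2$.

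Choose a disk $D_n$ of radius less than $1/n$, with $[0,T]\times\overline{D_n}\subset\cA_{n-1}$. Choose an eddy $b_n=i\nabla\psi_n$ supported in $D_n$, with $\|\curl b_n\|_{L^1}\le\ve_n$. By \eqref{eddy} and \eqref{ind}, if its radius is small then
\[
U_n=V_{n-1}+\sin\vartheta_{n-1}\,b_n
\]
has stress $O(\ve_n^2)$, and its energy is constant up to $O(\ve_n^2)$. We may also require that $\|V_{n-1}b_n\|_{L^1}+\|\dot c_n\cR\psi_n\|_{L^1}\le\ve_n^2/10$. Apply Theorem \ref{C} to $U_n$ with $G=O(\ve_n^2)$, and put $u_n=u_\la$ for a large $\la$. Then
\begin{equation}\label{cauchy}
\|u_n-U_n\|+\|\curl u_n-\curl u_{n-1}\|_{L^1}\le C\ve_n ,
\end{equation}
where the previous solution is read as zero if $n=1$.

For $t\ge t_n$, $u_n-b_n$ tends to $V_{n-1}$ in $L^1_{\rm loc}$ as $\la\to\infty$. The field $u_n+c_nb_n$ is a subsolution with stress $-2c_nb_n(u_n-b_n)-\dot c_n\cR\psi_n$, and its energy is $\|u_n\|^2-\sin^2\vartheta_n+2c_n\langle u_n-b_n,b_n\rangle$. So it satisfies \eqref{ind} with room to spare. It remains to make the perturbation and the stress vanish near the disks in (iv).

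Let $\varrho=4\Lambda^{-4}$ and $\Psi=c_n\psi_n$. Let $\Psi_j$ be $\Psi-\Psi(X_j)$ times a cutoff which equals $1$ on $B(X_j;\varrho)$ and is supported in $B(X_j;2\varrho)$. Correct $\Psi_j$ by a multiple of a bump in the annulus so that it has zero mean. Then $|\nabla^m\Psi_j|\le C\varrho^{1-m}$ and $|\nabla^m\partial_t\Psi_j|\le C\Lambda\varrho^{-m}$, with $C$ independent of $\la$. Put $w_n=i\nabla(\Psi-\sum\Psi_j)$. It vanishes on the disks $B(X_j;\varrho)$, and it differs from $c_nb_n$ by $o(1)$ in $L^2$, as does its curl in $L^1$. The field $u_n+w_n$ has stress
\[
R=-2u_nw_n-w_n^2+(2c_n+c_n^2)b_n^2-\dot c_n\cR\psi_n+\sum\cR\partial_t\Psi_j,
\]
which differs from the previous stress by $o(1)$ in $L^1$. On $B(X_j;\varrho)$ we have $\curl\partial R=0$ and $|\nabla^mR|\le C\Lambda\varrho^{-m}$. Subtract $\bar\partial^2$ of a cut-off Airy function in each of these disks. The resulting stress $R_n$ vanishes on each $B(X_j;\varrho/2)$, and the change is $O(\Lambda^2\varrho^2)$ in $L^1$.

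Let $\cA_n(t)$ be $D_n$ minus the closed disks of radius $\Lambda^{-4}$ around the $X_j(t)$. It is a clearing for $u_n$: to the old paths $o_j$ we add the $X_j$, with $\rho_j=\Lambda^{-2}$. It contains a cylinder, since these disks sweep an area $O(\Lambda^{-2})$. This completes the step. For $n\ge2$ we have $U_n(0)=u_{n-1}(0)$, so Lemma \ref{NS} applies.

It remains to identify the limit of $u_n$. By \eqref{ind} and \eqref{cauchy}, the fields
\[
u_n-\sum_{j<n}\sin\vartheta_{j-1}\cos\vartheta_j\,b_j-\sin\vartheta_{n-1}\,b_n
\]
converge in $C([0,T];L^2)$ to a field of norm $O(\ve_0)$. On a compact subset of $[0,1)$ the subtracted terms do not depend on $n$, for large $n$. For $t\ge1$ they reduce to $b_n$. Hence $u_n$ converges in $C_wL^2$ to a field $u$, strongly for $t<1$. For $t\ge1$ we have $u_n-b_n\to u$ strongly and $\|u\|=O(\ve_0)$. The disks $D_n$ shrink to a point $x_*$, so $|b_n|^2\rightharpoonup\delta_{x_*}$. Since $\|u_n\|\to\|u_0\|$, this proves (b) and (c).

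Furthermore, $u_n^2-\mathbf 1_{\{t\ge1\}}b_n^2\to u^2$ in $L^1$ of space-time, and $\curl\partial(b_n^2)=0$. So $u$ is a weak solution. By \eqref{cauchy} the vorticities $\omega_n$ converge in $C([0,T];L^1)$, and $u_n\to u$ in $L^1_{\rm loc}$. We may thus pass to the limit in $\partial_t\beta(\omega_n)+\dive(u_n\beta(\omega_n))=0$, for bounded $\beta\in C^1$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We use Theorem \ref{C} with $\bar u=0$ and with a large cylinder for $\cA$. Call $(U,R,E)$ \emph{admissible} if $R$ has compact support and $G>C_0\|R\|_{L^1}$, and put $M=\max_t(\|\curl U\|_{L^1}+C_0\sqrt G)$.

If $R(0)=0$, we can make $G(0)$ as small as we please while preserving admissibility. For this we add, by \eqref{eddy}, an eddy of very small radius. Its amplitude is supported near $t=0$ and is largest at $t=0$, where it is slightly less than $\sqrt{G(0)}$. This operation, which we call \emph{filling}, increases $M$ by as little as we please.

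Let $\ve_n=2^{-n}\ve_0$. Take $U_*=a(t)b$, where $b$ is an eddy and $a$ is nonzero and compactly supported in $(1,2)$. It is admissible for large $E$, and it is not a solution. So, for small $\ve_0$, no field within $C\ve_0$ of $U_*$ in $L^\infty([1,2];L^2)$ is a weak solution. Fill it to obtain $(U_1,R_1,E_1)$ with $G_1(0)<\ve_1^2$.

Suppose that $(U_n,R_n,E_n)$ is admissible and $G_n(0)<\ve_n^2$. Choose $t'>0$ so that, on $[0,2t']$, $G_n<\ve_n^2$ and $\curl U_n$ varies by less than $\ve_n$ in $L^1$. Let $u_n$ be given by Theorem \ref{C}, for a large $\la$, and let $v=u_n-U_n$. Choose a smooth $s(t)$, equal to $t$ near $0$ and to a constant $s_1$ for $t\ge t'$, with $0\le\dot s\le1$. Let $\beta(t)$ increase from $0$ to $1$ on $[t',2t']$. Fix a radial $\phi\in C_c^\infty$ with $\int\phi=1$ and $\int|x|^2\phi=0$. Then $\delta_0-\phi=\Delta^2\Phi$ for a compactly supported radial $\Phi$, so $\delta_0-\phi=\curl\partial N$ with $N=8i\bar\partial^2\Phi$ bounded. Put
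\[
v'(t)=v(s(t))-\beta(t)\big(v(s_1)-\phi*v(s_1)\big).
\]
Then $U_n+v'$ equals $u_n$ near $t=0$. It is a subsolution with stress
\[
R_n-2U_nv'-v'^2+\dot s\,(2U_nv+v^2-R_n)(s(t))+\dot\beta\,N*\curl v(s_1),
\]
which vanishes near $t=0$. We have $\|v'\|\le C\ve_n$. By (i) and (iii), the terms $U_nv$, $U_nv'$, $N*\curl v$ and $\phi*\curl v$ tend to zero in $L^1$ as $\la\to\infty$. So the stress and the energy differ from those of $U_n$ by $O(\ve_n^2)$. The stress is antiholomorphic and $O(|x|^{-4})$ at infinity, so we can make its support compact. We obtain an admissible triple with $E_{n+1}=E_n+C\ve_n^2$.

For $t\le2t'$ its vorticity is, up to $O(\ve_n)$ in $L^1$, a convex combination of $\curl u_n(s(t))$ and $\curl U_n(s(t))$, and $G=O(\ve_n^2)$. For $t\ge2t'$ its vorticity is $\curl U_n+o(1)$. Hence $M$ increases by $O(\ve_n)$. Fill this triple to obtain $U_{n+1}$, with $G_{n+1}(0)<\ve_{n+1}^2$.

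We have $\|U_{n+1}-U_n\|\le C\ve_n$, so $U_n$ converges in $C([0,T];L^2)$ to a field $u$ which is not a weak solution. Taking each $\la$ large, we also have $u_n\to u$ in $C_wL^2$, and $\|u_n(0)-U_n(0)\|\le\ve_n$. The difference $U_{n+1}(0)-u_n(0)$ is a multiple of an eddy of arbitrarily small radius, so Lemma \ref{NS} applies. Finally, $M$ stays bounded along the iteration, so the vorticity of $u_0=u(0)$ is a finite measure.
\end{proof}

\section{Conclusions}

Of the two known properties of viscosity solutions, renormalization survives at $p=1$ and conservation of energy does not. In Theorem \ref{A} the distribution function of the vorticity is independent of time, and the Navier--Stokes solutions dissipate a vanishing amount of energy. The missing energy is stored in ever smaller vortices. The transfer is entirely nonlinear, in contrast with the radial example of \cite{LMN}, where the enstrophy defect comes from the heat equation. Theorem \ref{B} shows that the sign condition in Delort's compactness theorem cannot simply be dropped, even for Navier--Stokes solutions with fixed initial data.

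Several problems remain. Our probes start far away, so it is natural to ask for examples with compactly supported vorticity, or on the torus. We obtain one sequence of viscosities and say nothing about the others. The dipoles need both signs, and we do not know whether energy can concentrate when the vorticity is nonnegative. Finally, our data are very far from a vortex sheet carried by a smooth curve, and for such sheets both questions of DiPerna and Majda deserve further study.

\end{document}
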